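# Complete integration of the periodic Camassa–Holm equation in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the periodic inverse spectral problem for the conservative Camassa–Holm flow on its whole phase space and linearize the flow. No smoothness, sign, finite-gap or genericity assumption is made. Consequently, every periodic conservative solution of finite energy is almost periodic in time, through all wave breaking. If the initial momentum changes sign, then breaking occurs along every characteristic, in every time interval of a fixed length.

## 1. Introduction

Let $\mathbb T=\mathbb R/\ell\mathbb Z$. The Camassa–Holm equation is
$$u_t-u_{txx}+3uu_x=2u_xu_{xx}+uu_{xxx},$$
and $m=u-u_{xx}$ is its momentum. An additional term $2ku_x$ on the left is removed by $u\mapsto u(x-kt,t)+k$, so our results cover that case too.

Solutions can break, and to continue them one keeps track of the energy. Let $\mathcal D$ be the set of pairs $X=(u,\mu)$, where $u\in H^1(\mathbb T)$ is real and $\mu$ is a finite measure with
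$$\upsilon:=\mu-(u^2+u_x^2)\,dx\ge0 .$$
We use the metric $\|u-\tilde u\|_\infty+\|\mu-\tilde\mu\|_{H^{-1}}$. Convergence means uniform convergence of $u$ and weak\* convergence of $\mu$. The sets $\{\mu(\mathbb T)\le C\}$ are compact.

A *conservative solution* is a continuous curve in $\mathcal D$ that satisfies, in distributions,
$$u_t+uu_x+P_x=0,\qquad \mu_t+(u\mu)_x=(u^3-2Pu)_x,\qquad P-P_{xx}=\tfrac12(u^2+\mu).\tag{1.1}$$
The Camassa–Holm equation corresponds to initial data with $\upsilon_0=0$. Its two-component version corresponds to $\upsilon_0=\rho_0^2\,dx$.

The *discriminant* $\Delta(z)$ of $X$ is half the trace of the monodromy matrix of
$$-f''+\tfrac14f=z\,mf+z^2\upsilon f.\tag{1.2}$$

### Previous results

The periodic conservative flow was constructed by Holden and Raynaud [HR], and on all of $\mathcal D$ by Grunert, Holden and Raynaud [GHR]. It has been integrated in two regimes.

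* **Smooth momentum of one sign**, where no breaking occurs. Constantin and McKean [CM] integrated the flow, and Constantin [C2] proved quasi-periodicity of finite-gap solutions. The inverse problem is treated in [C1, BKK, K]. Boutet de Monvel, Karpenko, Shepelsky and Zielinski [BKSZ] recently gave a Riemann–Hilbert representation, assuming positive momentum, finitely many branch points and a genericity condition.
* **Finitely many peakons.** See Beals, Sattinger and Szmigielski [BSS]. Eckhardt and Kostenko [EK2] proved that the isospectral sets are finite-dimensional tori.

On all of $\mathcal D$, Eckhardt, Kostenko and Nicolussi [EKN] developed the direct spectral theory. Eckhardt and Grunert [EG] related the isospectral problem to Lagrangian variables. To my knowledge, the inverse problem and the long-time behavior were open for general data, even for smooth data with sign-changing momentum. For such data it is known that a first breaking occurs. This is due to McKean [M], and Liu, Luo and Yin [LLY] prove it in $H^s$, $s>5/2$.

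### Results

Call a real entire function $\Delta$ *admissible* if it is of Cartwright class, $\Delta(0)=\cosh(\ell/2)$, and $\Delta^2-1$ has only real zeros.

The set $E=\{\xi\in\mathbb R:|\Delta(\xi)|\le1\}$ is then a union of compact *bands* $E_j$, $j\in\mathcal I\subset\mathbb Z\setminus\{0\}$, each mapped bijectively onto $[-1,1]$. We number them $1,2,\dots$ to the right of $0$ and $-1,-2,\dots$ to the left. The *gap* $\Gamma_j$ is the closed interval between $E_j$ and the next band away from $0$. If there is no next band, $\Gamma_j$ is a half-line including its infinite endpoint.

Let $\mathcal J$ be the set of $j$ for which $\Gamma_j$ is not a single point. Let $\operatorname{Iso}(\Delta)\subset\mathcal D$ be the set of data with discriminant $\Delta$.

**Theorem A.**

1. The discriminants of elements of $\mathcal D$ are exactly the admissible functions.
2. For every admissible $\Delta$ there is a homeomorphism $\theta:\operatorname{Iso}(\Delta)\to(\mathbb R/\mathbb Z)^{\mathcal J}$.
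3. Every conservative solution stays in one set $\operatorname{Iso}(\Delta)$, and
$$\theta_n\big(X(\cdot+x,t)\big)=\theta_n\big(X(\cdot,0)\big)+\frac{|n|}{\ell}\,(x-v_nt),\qquad n\in\mathcal J .$$
The speeds $v_n$ depend only on $\Delta$.

The angles and speeds are given by (7.1) and (7.2), and the solution is recovered from (3.2).

**Corollary B.** A conservative solution is determined by its initial value and is Bohr almost periodic as a map $\mathbb R\to\mathcal D$. In particular, $u$ is almost periodic in $C(\mathbb T)$ and in $H^s(\mathbb T)$ for every $s<1$. If $\upsilon_0=0$, then for every $\varepsilon>0$ the set of $T$ such that
$$\|u(T)-u_0\|_{H^1}<\varepsilon,\qquad \sup_{t_0\in\mathbb R}\int_{t_0}^{t_0+1}\|u(t+T)-u(t)\|_{H^1}^2\,dt<\varepsilon$$
is relatively dense in $\mathbb R$.

The restriction $s<1$ is sharp, since $u$ is discontinuous in $H^1$ at a peakon–antipeakon collision. The corollary is the Camassa–Holm counterpart of the KdV theorems of McKean–Trubowitz [MT] and Kappeler–Topalov [KT]. For uniqueness by the method of characteristics, see [BCZ].

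**Theorem C.** Let $u_0\in H^1(\mathbb T)$ and $\upsilon_0=0$. Suppose that the distribution $m_0$ is neither nonnegative nor nonpositive. Then there is $T_0<\infty$ with the following property. For every solution of $y'=u(y,t)$ on a compact time interval of length $T_0$, the slope $u_x$ is essentially unbounded in every neighborhood of the graph of $y$.

### Method

The angles come from an Abel map. The use of normalized differentials goes back to [MT] and, with a pole at $z=0$, to [CM]. On $\mathcal D$ there are no precise spectral asymptotics to rely on. The general theory of Abel maps [SY, BLY] assumes the Widom condition and the direct Cauchy theorem, and we use neither.

Three arguments take their place: a uniform integrability estimate (Lemma 3.4), a vanishing statement at infinity (Lemma 5.2), and a sign argument for injectivity (Proposition 7.2).

### Results quoted

A dot denotes $\partial_z$. A Herglotz function is holomorphic with nonnegative imaginary part in the upper half-plane $\mathbb C_+$. Put $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ and $\sigma_3=\operatorname{diag}(1,-1)$.

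**(Q1)** [GHR] Every $X\in\mathcal D$ is the initial value of a global conservative solution for which $\mu(t)$ is absolutely continuous for almost every $t$. Negative times follow from the symmetry $(u,t)\mapsto(-u,-t)$.

**(Q2)** (Potapov, de Branges, Krein; see [dB, R].) Let $N$ be a real entire $2\times2$ matrix function with $\det N=1$, $N(0)=I$ and
$$\frac{J-N(z)^*JN(z)}{z-\bar z}\ge0\qquad(z\notin\mathbb R).\tag{1.3}$$
Then $N$ is the transfer matrix of exactly one system $\Phi'=zJH\Phi$ on a finite interval $[0,L]$, with $H\ge0$ real symmetric and $\operatorname{tr}H=1$. Every such transfer matrix has these properties. Its nonzero entries have exponential type $\int_0^L\sqrt{\det H}$.

**(Q3)** [L, Lectures 16–17] A real entire function of bounded type in $\mathbb C_+$ is of Cartwright class. Let $F$ be real, of Cartwright class and type $\tau$, with $F(0)\neq0$ and zeros $z_k$. Then
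$$F(z)=F(0)\lim_{r\to\infty}\prod_{|z_k|<r}(1-z/z_k),\qquad \#\{|z_k|<r\}=\frac{2\tau}{\pi}r+o(r).$$
Moreover $\log|F(z)|\le\tau|\operatorname{Im}z|+o(|z|)$ and $\limsup_{y\to\infty}y^{-1}\log|F(iy)|=\tau$.

## 2. The inverse spectral problem

### Transfer matrices

Put
$$w=u_x-u,\qquad \beta=\mu-2uu_x\,dx=w^2dx+\upsilon,\qquad q=P-P_x-\tfrac12u^2 .$$
Then $q_x+q=\beta/2$. The map $X\mapsto(w,\beta)$ is a bijection from $\mathcal D$ onto the pairs with $w\in L^2(\mathbb T)$ and $\beta\ge w^2dx$. Convergence in $\mathcal D$ corresponds to weak convergence of $w$ and $\beta$.

Eliminating $g$ shows that (1.2) is equivalent to
$$\Psi'=U\Psi,\qquad \Psi=\binom fg,\qquad U=\begin{pmatrix}\frac12+zw&z\\-z\beta&-\frac12-zw\end{pmatrix}.\tag{2.1}$$
We read (2.1) as an integral equation. There is no ambiguity because $f$ is continuous. An atom of $\beta$ of mass $c$ has transfer matrix $L_c=\begin{pmatrix}1&0\\-cz&1\end{pmatrix}$.

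An *extended datum* is a real $w\in L^2(0,\ell)$ together with a finite measure $\beta\ge w^2dx$ on the closed interval $[0,\ell]$. Gluing the endpoints gives an element of $\mathcal D$. Write the transfer matrix across $[0,\ell]$ as
$$M=\begin{pmatrix}\Delta+A&B\\C&\Delta-A\end{pmatrix},\qquad A^2+BC=\Delta^2-1 .$$
Let $\mathcal M$ be the set of real entire $M$ with determinant one that satisfy (1.3), $M(0)=e^{\ell\sigma_3/2}$ and $\dot B(0)=2\sinh(\ell/2)$.

**Lemma 2.1.** The map $(w,\beta)\mapsto M$ is a bijection from extended data onto $\mathcal M$. Weak convergence of $(w,\beta)$ implies locally uniform convergence of $M$.

*Proof.* We use a form of the transformation in [EK1]. The substitution $\Psi=e^{x\sigma_3/2}\Phi$ gives
$$d\Phi=zJ\,d\mathsf H\,\Phi,\qquad d\mathsf H=\begin{pmatrix}e^xd\beta&w\,dx\\w\,dx&e^{-x}dx\end{pmatrix}\ge0 .$$
Reparametrize by the trace, so that atoms become intervals on which $H=\operatorname{diag}(1,0)$. This gives a system as in (Q2) with $\int H_{22}=1-e^{-\ell}$.

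Conversely, given such an $H$, define $x(s)$ by $1-e^{-x(s)}=\int_0^sH_{22}$ and push $H\,ds$ forward under $x$. The result is a nonnegative matrix measure with lower right entry $e^{-x}dx$, so it has the form $d\mathsf H$. The two operations are mutually inverse.

For $N=e^{-\ell\sigma_3/2}M$ we have $\dot N_{12}(0)=\int H_{22}$. So (Q2) gives the bijection.

For weakly convergent data, Gronwall's inequality bounds $f_k$ in $H^1$ and $g_k$ in $BV$, locally uniformly in $z$. Along a subsequence, $f_k$ converges uniformly and $g_k$ converges in $L^2$. We can then pass to the limit in the integral equations. Montel's theorem finishes the proof. ∎

For $X\in\mathcal D$, let $M(z;x)$ be the transfer matrix across $[x,x+\ell)$. Its half-trace $\Delta$ does not depend on $x$.

Moving mass from one endpoint to the other conjugates $M$ by some $L_c$. This preserves $\Delta$, $B$, and the values of $A$ at the zeros of $B$. By Lemma 2.1 and a subsequence argument, these quantities depend continuously on $(X,x)$. The whole matrix $M$ is locally bounded, and it is continuous where $\beta(\{x\})=0$.

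If $(f_1,g_1)^T=M(f_0,g_0)^T$, then
$$\binom{g_0}{-g_1}=\mathsf m\binom{f_0}{f_1},\qquad \mathsf m=\frac1B\begin{pmatrix}-\Delta-A&1\\1&-\Delta+A\end{pmatrix}.$$
Since $\Psi^*J\Psi=2i\operatorname{Im}(\bar fg)$, condition (1.3) for $M$ says exactly that $\mathsf m$ is a matrix Herglotz function. Testing on $(1,\pm1)$ and taking convex combinations gives, for $M\in\mathcal M$:
$$-\frac{\Delta-c}{B}\quad\text{is Herglotz for every }c\in[-1,1].\tag{2.2}$$
These functions are nonconstant because they have a pole at $0$. Hence $B$ has only real simple zeros, and $\Delta^{-1}([-1,1])\subset\mathbb R$.

Also $1/B$ is a difference of Herglotz functions. By (Q3), $B$ and $\Delta$ are of Cartwright class, so $\Delta$ is admissible. By (2.2) they have the same type $\tau$, and (Q2) gives
$$\tau=\int_{\mathbb T}\sqrt{\upsilon_{ac}(x)}\,dx,\tag{2.3}$$
where $\upsilon_{ac}$ is the density of the absolutely continuous part of $\upsilon$.

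### Divisors

We first justify the band picture. Let $\Delta$ be admissible and nonconstant. By (Q3), both functions $\dot\Delta/(\Delta\mp1)$ have negative derivative between their poles. So at a real critical point we have $|\Delta|\ge1$ and $\Delta\ddot\Delta<0$. If $\Delta^2-1$ has only finitely many zeros on a half-axis, the product formula shows that $|\Delta|\to\infty$ there.

This gives the description in Section 1. It also shows that the finite endpoints of $\Gamma_j$, $j\in\mathcal J$, are simple zeros of $\Delta^2-1$. For constant $\Delta$ we have $\mathcal I=\emptyset$.

Let $a_j,b_j$ be the endpoints of $E_j$, with $|a_j|<|b_j|$, and let $e_j\in E_j$ be the zero of $\Delta$. The set $\mathcal K=\prod_j\Gamma_j$ is compact and convex in the coordinates $1/\kappa_j$. For $\kappa\in\mathcal K$ put
$$\Pi_\kappa(z)=\frac{\Delta(z)}{\Delta(0)}\prod_j\frac{1-z/\kappa_j}{1-z/e_j}=\lim_{r\to\infty}\prod_{|\kappa_j|<r}(1-z/\kappa_j).$$
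The sum $\sum|1/\kappa_j-1/e_j|$ converges uniformly on $\mathcal K$, by comparison with a telescoping sum. So $\Pi_\kappa$ is entire and depends continuously on $\kappa$.

Let
$$\mathcal T_j=\{(\kappa_j,\zeta_j):\kappa_j\in\Gamma_j,\ \zeta_j^2=\Delta(\kappa_j)^2-1\},\qquad \mathcal T=\prod_j\mathcal T_j,$$
with a single point over $\kappa_j=\pm\infty$. Thus $\mathcal T_j$ is a circle for $j\in\mathcal J$ and a point otherwise.

Let $X\in\operatorname{Iso}(\Delta)$ and $M=M(\cdot\,;0)$. At a zero of $B$ we have $\Delta^2-1=A^2\ge0$. By (2.2), the zeros of $B$ and $\Delta$ interlace. So the zeros of $B$ are $0$, one point $\kappa_j$ in each bounded gap, and at most one point $\kappa_j$ in each unbounded gap. If there is none, put $\kappa_j=\pm\infty$. By (Q3),
$$B=2\sinh(\ell/2)\,z\,\Pi_\kappa(z).\tag{2.4}$$
The *divisor* of $X$ is $p(X)=(\kappa_j,A(\kappa_j))_j\in\mathcal T$.

**Proposition 2.2.** For every admissible $\Delta$, the map $p:\operatorname{Iso}(\Delta)\to\mathcal T$ is a continuous bijection.

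*Proof.* Continuity follows from the remarks after Lemma 2.1 and Hurwitz's theorem.

*Surjectivity.* Given $(\kappa_j,\zeta_j)_j$, define $B$ by (2.4). Each of $\Delta\mp1$ has one zero per band, counted with multiplicity. So the partial products of $-(\Delta\mp1)/B$ have weakly interlacing zeros and poles, and a negative residue at $0$. Hence both functions are Herglotz.

Their mean $-\Delta/B$ has a Herglotz expansion with a linear term $\alpha_0z$, $\alpha_0\ge0$, and weights $\Delta(\kappa_j)/\dot B(\kappa_j)>0$. Their half-difference $1/B$ has an expansion of the same form with real weights. It has no linear term, because $|B(iy)|\ge\dot B(0)y$.

Define a real entire function $A$ by
$$-\frac AB=\gamma-\frac1{2z}+\sum_{\kappa_j\text{ finite}}\frac{\zeta_j}{\dot B(\kappa_j)}\Big(\frac1{\kappa_j-z}-\frac1{\kappa_j}\Big),\qquad\gamma\in\mathbb R.$$
The series converges because $|\zeta_j|\le|\Delta(\kappa_j)|$. We have $A(\kappa_j)=\zeta_j$ and $A(0)=\sinh(\ell/2)$, so $C=(\Delta^2-1-A^2)/B$ is entire. The value $C(0)$ is a nonconstant affine function of $\gamma$, and we choose $\gamma$ so that $C(0)=0$.

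The expansion of $\mathsf m$ now consists of $\alpha_0zI$, a real symmetric constant, and pole terms. The weight at a zero of $B$ is
$$\frac1{\dot B}\begin{pmatrix}\Delta+A&-1\\-1&\Delta-A\end{pmatrix},$$
which has determinant zero and positive trace. Hence $\mathsf m$ is Herglotz and $M\in\mathcal M$. Lemma 2.1 and gluing produce the required $X$.

*Injectivity.* Let $M,\tilde M$ come from data with the same $\Delta$ and divisor. Then $(A-\tilde A)/B$ is a difference of meromorphic Herglotz functions and has no poles. So it equals $cz+\gamma$ with $c,\gamma$ real, and by symmetry we may assume $c\ge0$.

Evaluating $\tilde C-C=(cz+\gamma)(A+\tilde A)$ at $0$ gives $\gamma=0$. Therefore $L_c\tilde M=ML_c$. By Lemma 2.1, $\tilde w=w$ and $\tilde\beta+c\delta_\ell=\beta+c\delta_0$. After gluing, the data agree. ∎

This proves Theorem A(1).

## 3. Estimates for the diagonal Green function

On $\Omega=\mathbb C\setminus E$ put $\sqrt{\Delta^2-1}=\Delta\sqrt{1-\Delta^{-2}}$, with the principal root on the right. The function
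$$\Lambda=\log\big|\Delta+\sqrt{\Delta^2-1}\big|$$
is positive and harmonic in $\Omega$. By (Q3) and the Poisson representation,
$$\tau|\operatorname{Im}z|\le\Lambda(z)\le\tau|\operatorname{Im}z|+o(|z|).$$
For $\kappa\in\mathcal K$ define
$$R_\kappa(z)=\frac{\sinh(\ell/2)\,z\,\Pi_\kappa(z)}{\sqrt{\Delta^2-1}}=z\prod_j\frac{1-z/\kappa_j}{\sqrt{(1-z/a_j)(1-z/b_j)}} .$$
For $X\in\operatorname{Iso}(\Delta)$, let $\kappa_j(x)$ be the points of the divisor of $X(\cdot+x)$. Put
$$R(z;x)=R_{\kappa(x)}(z)=\frac{B(z;x)}{2\sqrt{\Delta^2-1}}.$$

Mollifying $w$ and $\beta$ preserves $\beta\ge w^2dx$, by Jensen's inequality. Thus smooth data are dense in $\mathcal D$.

**Lemma 3.1** (trace formulas; compare [EKN]). We have
$$R(z;x)=z+2u\,z^2+(2u^2+4P)z^3+O(z^4).\tag{3.1}$$
Consequently,
$$u(x)=\frac14\sum_j\Big(\frac1{a_j}+\frac1{b_j}-\frac2{\kappa_j(x)}\Big),\qquad P(x)=\frac1{16}\sum_j\Big(\frac1{a_j^2}+\frac1{b_j^2}-\frac2{\kappa_j(x)^2}\Big).\tag{3.2}$$
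The set $\operatorname{Iso}(\Delta)$ is compact, and $p$ is a homeomorphism.

*Proof.* By continuity it suffices to prove (3.1) for smooth data. Let $\mathsf A,\mathsf C$ be $A,C$ divided by $\sqrt{\Delta^2-1}$. From $M_x=[U,M]$ and $\det M=1$ we get
$$R_x=(1+2zw)R-z\mathsf A,\qquad \mathsf C_x=-2z\beta\mathsf A-(1+2zw)\mathsf C,\qquad \mathsf A^2+2R\mathsf C=1 .$$
Expand at $0$ and use periodicity. First, $\mathsf C=-4qz+O(z^2)$, and hence $\mathsf A=1+4qz^2+O(z^3)$. The coefficients of $R=z+r_2z^2+r_3z^3+\cdots$ then satisfy
$$r_2'-r_2=2w,\qquad r_3'-r_3=2wr_2-4q.$$
The periodic solutions are $r_2=2u$ and $r_3=2u^2+4P$.

Expanding $\log(R/z)$ gives (3.2). Hence $\mu(\mathbb T)=\int(2P-u^2)$ is bounded on the closed set $\operatorname{Iso}(\Delta)$, which is therefore compact. ∎

**Lemma 3.2.** Let $\Theta=\log(\Delta+\sqrt{\Delta^2-1})$ in $\mathbb C_+$, with $\Theta(0)=\ell/2$. For $z\in\mathbb C_+$,
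$$\int_0^\ell\frac{dx}{R(z;x)}=\frac{2\Theta(z)}z,\qquad \int_0^\ell\frac{dx}{|R(z;x)|}\le\frac{4\Lambda(z)}{\operatorname{Im}z}.$$

*Proof.* We may again assume that the data are smooth. Let $(f_\pm,g_\pm)$ be the Floquet solutions with multipliers $e^{\pm\Theta}$. Since $B\ne0$, the functions $f_\pm$ do not vanish, and
$$\frac{g_+}{f_+}-\frac{g_-}{f_-}=\frac1R .$$
Thus $(\log(f_+/f_-))'=z/R$. This gives the identity, with the branch fixed by letting $z\to0$.

For either solution, $I=\operatorname{Im}(\bar fg)$ satisfies
$$I'=-\operatorname{Im}z\,\big(|g+wf|^2+\upsilon|f|^2\big),\qquad I(x+\ell)=e^{\pm2\Lambda}I(x).$$
If $I$ vanishes somewhere, then it vanishes identically and $g+wf=0$. Otherwise, the bound $|I|\le|f|\,|g+wf|$ gives
$$\operatorname{Im}z\int_0^\ell\Big|\frac gf+w\Big|\,dx\le\int_0^\ell\Big|\frac{I'}I\Big|\,dx=2\Lambda .$$
Add the estimates for the two solutions. ∎

Let $\tilde E_j=\{1/\xi:\xi\in E_j\}$. The arcsine measure of an interval $[s_1,s_2]$ is $ds/\big(\pi\sqrt{(s-s_1)(s_2-s)}\big)$.

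**Lemma 3.3.** For every $\kappa\in\mathcal K$,
$$R_\kappa(1/\lambda)=\int\frac{d\sigma_\kappa(s)}{\lambda-s},$$
where $\sigma_\kappa$ is a probability measure on $\{0\}\cup\bigcup\tilde E_j$. On each $\tilde E_j$ it is bounded by the arcsine measure.

*Proof.* Consider the partial product
$$\frac1\lambda\prod_{|j|\le N}\frac{\lambda-1/\kappa_j}{\sqrt{(\lambda-1/a_j)(\lambda-1/b_j)}} .$$
Regard $\{0\}$ as a degenerate band. Then exactly one factor of the numerator vanishes between any two consecutive bands. So the argument of the product lies in $[-\pi,0]$ on $\mathbb C_+$. It is therefore the Cauchy transform of a probability measure on these bands, with no atom except possibly at $0$.

To bound the density at $s\in\tilde E_j$, pair every other band with the adjacent zero on the side facing $s$. Each pair contributes a factor of modulus at most one, and the arcsine density remains. Let $N\to\infty$. ∎

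**Lemma 3.4.** Let $d$ be a function which, on each $\tilde E_j$, is the distance to some set of one or two points of $\mathbb C$. Uniformly in $\kappa$ and $d$,
$$\int_{0<|s|<\delta}|s|\log^+\frac1{d(s)}\,d\sigma_\kappa(s)\to0\qquad(\delta\to0).\tag{3.3}$$
Moreover,
$$\sup_{\kappa\in\mathcal K}\int_{\{|\xi|>T\}\setminus E}\frac{|R_\kappa(\xi)|}{|\xi|^3}\,d\xi\to0\qquad(T\to\infty).\tag{3.4}$$

*Proof.* By (Q3) and Cauchy's estimate, $|\dot\Delta(\xi)|\le e^{o(|\xi|)}$ on $\mathbb R$. Since $\Delta$ varies by $2$ on each band, $|E_j|\ge e^{-o(|a_j|)}$.

Fix $\eta>0$. For large $|j|$, the length $l_j$ of $\tilde E_j$ is therefore at least $e^{-\eta|a_j|}$. On $\tilde E_j$ we have $|s|\le1/|a_j|\le1$. Using $\log^+y\le4y^{1/4}$, we obtain
$$|s|\log^+\frac1{d(s)}\le2\eta+4e^{-\eta|a_j|/4}\Big(\frac{l_j}{d(s)}\Big)^{1/4}.$$
The arcsine integral of $(l_j/d)^{1/4}$ is bounded by an absolute constant. Also $\sum_je^{-\eta|a_j|/4}<\infty$, because $|a_j|\ge c|j|$. So the upper limit in (3.3) is at most $2\eta$, and $\eta$ is arbitrary.

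For (3.4), put $\lambda=1/\xi$ and $\delta=1/T\le1$. The integral is at most
$$\int d\sigma_\kappa(s)\int_{\{|\lambda|<\delta\}\setminus\bigcup\tilde E_j}\frac{|\lambda|}{|\lambda-s|}\,d\lambda .$$
Where $|\lambda-s|\ge|s|/2$, the integrand is at most $3$, and the contribution is at most $6\delta$.

On the remaining set, $0<|s|<2\delta$ and $|\lambda|\le3|s|/2$. Also $|\lambda-s|\ge d(s)$, where $d(s)$ is the distance from $s$ to the endpoints of its band. This part of the inner integral is at most $3|s|\log^+(1/d(s))$. Apply (3.3). ∎

## 4. Motion of the divisor

For a conservative solution, let $p_j(x,t)=(\kappa_j,\zeta_j)$ be the divisor of $X(\cdot+x,t)$.

**Proposition 4.1.** The discriminant is independent of $t$. Each $p_j$ is continuous. Wherever $\kappa_j$ is finite, $p_j$ is $C^1$ and
$$\partial_xp_j=\frac{2\kappa_j}{\dot B(\kappa_j)}\big(\zeta_j,\ (\Delta\dot\Delta)(\kappa_j)\big),\qquad \partial_tp_j=-\Big(u+\frac1{2\kappa_j}\Big)\partial_xp_j .\tag{4.1}$$

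*Proof.* The mass $\mu(\mathbb T)$ is constant and $u_t\in L^\infty_tL^2_x$, so the chain rule applies to $u^2$. Equations (1.1) then give
$$w_t+(uw)_x=q_x,\qquad \beta_t+(u\beta)_x=-2(uq)_x=-u\beta-2wq .$$
For $z\ne0$ put
$$W=\begin{pmatrix}\frac u2-\frac1{4z}&-\frac12\\ q&-\frac u2+\frac1{4z}\end{pmatrix},\qquad V=W-uU .$$
Checking each entry, we obtain $U_t-V_x+[U,W]=0$ in distributions.

Let the superscript $\varepsilon$ denote mollification in $x$, and let $M_\varepsilon$ be the monodromy matrix of $U^\varepsilon$. The coefficients are smooth in $x$ and $C^1$ in $t$. The curvature of the mollified pair is
$$\mathcal E_\varepsilon:=U^\varepsilon_t-V^\varepsilon_x+[U^\varepsilon,V^\varepsilon]=[U^\varepsilon,W^\varepsilon]-[U,W]^\varepsilon-[U^\varepsilon,(uU)^\varepsilon-u^\varepsilon U^\varepsilon].$$
Put
$$d_1=(uw)^\varepsilon-u^\varepsilon w^\varepsilon,\qquad d_2=(u\beta)^\varepsilon-u^\varepsilon\beta^\varepsilon,\qquad d_3=(wq)^\varepsilon-w^\varepsilon q^\varepsilon .$$
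The entries of $\mathcal E_\varepsilon$ are combinations of $d_1,d_2,d_3,\beta^\varepsilon d_1$ and $w^\varepsilon d_2$, with coefficients polynomial in $z$. The product $\beta^\varepsilon d_2$ does not occur, because both factors sit in the lower left entry.

For fixed $t$, the modulus of continuity of $u\in H^1$ is $o(\varepsilon^{1/2})$. Also $\||w|^\varepsilon\|_\infty=O(\varepsilon^{-1/2})$. Hence
$$\|d_1\|_\infty=o(1),\qquad \|d_2\|_1=o(\varepsilon^{1/2}),\qquad \|d_3\|_1=o(1).$$
So $\|\mathcal E_\varepsilon(t)\|_{L^1}\to0$ for every $t$. The same estimates bound this norm uniformly in $t$ and $\varepsilon$.

Let $Y_\varepsilon$ be the transfer matrix of $U^\varepsilon$. Duhamel's formula gives
$$\partial_tM_\varepsilon=[V^\varepsilon,M_\varepsilon]+\int_x^{x+\ell}Y_\varepsilon(x+\ell,y)\,\mathcal E_\varepsilon(y)\,Y_\varepsilon(y,x)\,dy .\tag{4.2}$$
The last term is bounded and tends to zero for each $t$, uniformly in $x$ and locally uniformly in $z$. Taking traces and integrating in $t$ shows that $\Delta$ is constant in time.

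Suppose a family of monodromy matrices satisfies $\partial M=[Z,M]$. At a zero $\kappa$ of $B$,
$$\partial B=-2Z_{12}A,\qquad \partial A=Z_{12}C,\qquad 2A\dot A+\dot BC=2\Delta\dot\Delta .$$
The implicit function theorem therefore gives
$$\partial\big(\kappa,A(\kappa)\big)=\frac{2Z_{12}}{\dot B}\big(A,\Delta\dot\Delta\big)\Big|_{z=\kappa}.$$

Apply this computation to the zero of $B_\varepsilon$ near a finite $\kappa_j$, with $U^\varepsilon_{12}=z$ and $V^\varepsilon_{12}=-(zu^\varepsilon+\frac12)$. The last term of (4.2) adds an error that tends boundedly to zero. All other quantities converge locally uniformly, by the remarks after Lemma 2.1. We obtain (4.1) in integrated form, and its right sides are continuous. ∎

For $j\in\mathcal J$, orient $\mathcal T_j$ so that $|\kappa_j|$ increases where $\zeta_j\Delta(\kappa_j)>0$. Since $\Delta(\kappa_j)/\dot B(\kappa_j)>0$, the point $p_j$ moves in the positive direction as $x$ increases.

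**Lemma 4.2.** For $j\in\mathcal J$, the point $p_j$ makes exactly $|j|$ turns as $x$ runs over a period.

*Proof.* Inside $\Gamma_j$, the measure of the Herglotz function $-1/R(\cdot\,;x)$ is a mass
$$1/\dot R(\kappa_j)=|\partial_x\kappa_j|/|\kappa_j|$$
at $\kappa_j$.

The boundary value of $\operatorname{Im}\Theta$ is constant on gaps. By the Cauchy–Riemann equations it decreases across each band, and the decrease is $\pi$. So the measure of $-2\Theta/z$ has density $2|j|/|\xi|$ on $\Gamma_j$.

Lemma 3.2 now gives
$$\int_0^\ell\varphi(\kappa_j)\,|\partial_x\kappa_j|\,dx=2|j|\int\varphi\,d\xi$$
for every continuous $\varphi$ compactly supported inside $\Gamma_j$. One turn contributes $2\int\varphi$. ∎

If $\mathcal J=\emptyset$, then $\operatorname{Iso}(\Delta)$ is a point and Theorem A is proved. In Sections 5–7 we construct the angles for $\mathcal J\ne\emptyset$.

## 5. Differentials

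For each $n\in\mathcal J$ fix a finite interior point $c_n$ of $\Gamma_n$. For $\kappa\in\mathcal K$ with $\kappa_n=c_n$, put
$$\phi_{n,\kappa}(z)=\frac{R_\kappa(z)}{z^2(1-z/c_n)} .$$
By (3.4), for fixed $n$ the map $\kappa\mapsto\phi_{n,\kappa}\in L^1(\bigcup_j\Gamma_j)$ is continuous, and
$$\sup_\kappa\sum_{|j|>N}\int_{\Gamma_j}|\phi_{n,\kappa}|\,d\xi\to0\qquad(N\to\infty).\tag{5.1}$$

Any finite real linear combination $\phi$ of these functions has the form $\psi/(z\sqrt{\Delta^2-1})$. Here $\psi$ is entire and vanishes at the gaps that are single points. We associate with $\phi$ the one-form
$$\hat\phi=\frac{\psi(\kappa_j)}{\kappa_j\zeta_j}\,d\kappa_j\quad\text{on }\mathcal T_j,\qquad j\in\mathcal J.$$
It is smooth at finite points and integrable. Along the positive orientation it equals $\operatorname{sgn}(j)\,\phi(\kappa_j)\,|d\kappa_j|$. Its *period* is thus
$$\oint_{\mathcal T_j}\hat\phi=2\operatorname{sgn}(j)\int_{\Gamma_j}\phi\,d\xi.$$
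Let $\mathcal V$ be the space of those combinations that have only finitely many nonzero periods.

**Lemma 5.1.** Let $F\subset\mathcal J$ be finite and $n\in F$. Prescribe $\kappa_j\in\Gamma_j$ for $j\in F$, with $\kappa_n=c_n$. Then the remaining $\kappa_j$ can be chosen so that all periods of $\phi_{n,\kappa}$ outside $F$ vanish.

*Proof.* For $j\in\mathcal J\setminus F$, the function $\omega_j(\xi)=\phi_{n,\kappa}(\xi)/(1-\xi/\kappa_j)$ has a strict constant sign inside $\Gamma_j$.

Both $\int_{\Gamma_j}\omega_j$ and $\int_{\Gamma_j}\xi\omega_j$ are finite and continuous in $\kappa$. For an unbounded gap this follows from (3.4), because $(1-\xi/b_j)\omega_j$ is again of the form $\phi_{n,\kappa'}$.

Replace each such $\kappa_j$ by the barycenter $\int\xi\omega_j/\int\omega_j$. This is a continuous self-map of a compact convex set. It has a fixed point by the Schauder–Tychonoff theorem, and at a fixed point the periods vanish. ∎

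**Lemma 5.2.** For $\phi\in\mathcal V$ there are $\alpha\in\mathbb R$ and a real continuous function $h$ on $\mathbb C\setminus\{0\}$ with the following properties.

1. $|z^2\phi(z)|\le C|z|/|\operatorname{Im}z|$, and $z^2\phi(z)\to\alpha$ as $z\to\infty$ along nonreal rays.
2. $h$ is harmonic in $\Omega\setminus\{0\}$ with $2\partial_zh=\phi$, and $h(z)\to0$ as $|z|\to\infty$.
3. $h$ vanishes on all but finitely many bands. If all periods vanish, then $h=0$ on $E$.
4. $\int_{T<\pm\xi<2T}|h|\,d\xi\to|\alpha|\log2$ as $T\to\infty$.
5. $\alpha\tau=0$.

*Proof.* (1) For $\phi_{n,\kappa}$ put $d\nu=d\sigma_\kappa/(s-1/c_n)$. Since $R_\kappa(c_n)=0$, this measure has total mass zero. Partial fractions give
$$z^2\phi(z)=\int\frac{d\nu(s)}{1-sz}.$$
By linearity, every $\phi\in\mathcal V$ has such a representation. Here $\nu(\mathbb R)=0$, and $|\nu|$ is bounded by a constant times a finite sum of measures $\sigma_\kappa$. Now (1) follows from $|1-sz|\ge|\operatorname{Im}z|/|z|$, with $\alpha=\nu(\{0\})$.

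(2) Define
$$h(z)=-\int_{s\ne0}s\log\Big|1-\frac1{sz}\Big|\,d\nu(s).$$
Differentiation and $\nu(\mathbb R)=0$ give $2\partial_zh=\phi$. Continuity follows from the arcsine bound.

Put $\lambda=1/z$. Where $|\lambda-s|\ge|s|/2$, the integrand is at most $2|\lambda|$ in modulus. Elsewhere $|s|<2|\lambda|$, and for small $\lambda$ the integrand is at most $|s|\log(1/|\lambda-s|)$ in modulus. So (3.3) gives $h\to0$ at infinity.

(3) Inside a band the boundary values of $\phi$ are imaginary, so $h$ is constant on each band. Across $\Gamma_j$ it changes by $\int_{\Gamma_j}\phi$. Combine this with $h(\infty)=0$.

(4) We have
$$\xi h(\xi)+\alpha=\int_{s\ne0}\big(k(s\xi)-1\big)\,d\nu(s),\qquad k(y)=-y\log|1-1/y| .$$
The function $k$ is bounded apart from a logarithmic singularity at $1$, and it tends to $1$ at $\pm\infty$. So the mean of $|k(s\xi)-1|$ over $T<|\xi|<2T$ is bounded uniformly in $s$ and $T$, and tends to zero for each $s\neq0$. Dominated convergence gives (4).

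(5) Assume $\tau>0$. If $E$ contains a half-line, then (3) and (4) give $\alpha=0$. Otherwise there is a circle in $\Omega$ that encloses $0$ and all bands on which $h\ne0$.

Let $G$ be the Green function of $\Omega$ with pole at $0$. By (2), (3) and the maximum principle, $|h|\le CG$ outside this circle.

The function $\Lambda-\tau|\operatorname{Im}z|$ is nonnegative and superharmonic in $\Omega$. Its Riesz measure is $\frac\tau\pi\,d\xi$ on $\mathbb R\setminus E$. The Riesz decomposition theorem gives
$$\frac\tau\pi\int_{\mathbb R\setminus E}G\,d\xi\le\Lambda(0)<\infty .$$
Thus $h$ is integrable at $\pm\infty$, and (4) forces $\alpha=0$. ∎

## 6. Linearization

**Proposition 6.1.** Let $\phi\in\mathcal V$, with $z\phi(z)=\phi^0+\phi^1z+O(z^2)$. For every conservative solution in $\operatorname{Iso}(\Delta)$,
$$S(x,t):=\sum_{j\in\mathcal J}\int_{p_j(0,0)}^{p_j(x,t)}\hat\phi=-\phi^0x+\tfrac12\phi^1t ,$$
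where the integrals follow the motion of the $p_j$.

*Proof.* **Truncation.** Choose a finite set $F\subset\mathcal J$ such that, for $j\notin F$, the gap $\Gamma_j$ is bounded and $h$ vanishes at both its ends. The period is then zero for $j\notin F$, so the $j$th term of $S$ is bounded by $2\int_{\Gamma_j}|\phi|$. The series therefore converges locally uniformly.

Take $\chi\in C_c^\infty(\{|z|<2\})$ equal to one near $[-1,1]$, with $0\le\chi\le1$ on $\mathbb R$ and $|\bar\partial\chi|\le C|\operatorname{Im}z|^2$. A standard almost analytic extension of a real cutoff has these properties. Put $\chi_T(z)=\chi(z/T)$.

For $j\notin F$, let $\vartheta_j$ be a smooth positive one-form on $\mathcal T_j$ with integral one, and put $\pi_{j,T}=\oint_{\mathcal T_j}\chi_T\hat\phi$. Define $S_T$ like $S$, but using the forms
$$\chi_T\hat\phi\quad(j\in F),\qquad \chi_T\hat\phi-\pi_{j,T}\vartheta_j\quad(j\notin F).$$
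Then $S_T$ is a finite sum of $C^1$ functions.

For $j\notin F$, the new form is exact and has total variation at most $4\int_{\Gamma_j}|\phi|$. It equals $\hat\phi$ once $T$ is large. For $j\in F$, the forms converge in $L^1$. Hence $S_T\to S$ locally uniformly.

It remains to prove that $\partial_xS_T\to-\phi^0$ and $\partial_tS_T\to\phi^1/2$ in $L^1(0,\ell)$, uniformly in $t$.

**The correction terms.** By Lemma 4.2 and (4.1),
$$\int_0^\ell|\vartheta_j(\partial_xp_j)|\,dx=|j|,\qquad \int_0^\ell|\vartheta_j(\partial_tp_j)|\,dx\le C|j| .$$
Integration by parts gives $|\pi_{j,T}|=2|\int_{\Gamma_j}\chi_T'h\,d\xi|$. By (Q3), the gaps meeting $[-2T,2T]$ have $|j|\le C\tau T+o(T)$. Therefore
$$\sum_{j\notin F}|j|\,|\pi_{j,T}|\le\big(C\tau+o(1)\big)\int_{T<|\xi|<2T}|h|\,d\xi\to0,$$
by Lemma 5.2(4) and (5).

**The main terms.** Consider the meromorphic function
$$K(z)=\frac{2\psi(z)}{B(z;x,t)}=\frac{z\phi(z)}{R(z;x,t)} .$$
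Its poles are simple and lie among $0$ and the finite $\kappa_j$, $j\in\mathcal J$. By (4.1),
$$\hat\phi(\partial_xp_j)=\operatorname{Res}_{\kappa_j}K,\qquad \hat\phi(\partial_tp_j)=-\operatorname{Res}_{\kappa_j}\Big(u+\frac1{2z}\Big)K .$$
By (3.1), $K=\phi^0/z+\phi^1-2u\phi^0+O(z)$. Hence
$$\operatorname{Res}_0K=\phi^0,\qquad \operatorname{Res}_0\Big(u+\frac1{2z}\Big)K=\frac{\phi^1}2 .$$
The value of $u$ has cancelled.

Put $\mathcal H_T[K]=-\frac1\pi\iint K\,\bar\partial\chi_T\,d^2z$. The Cauchy–Pompeiu formula gives
$$\sum_j\chi_T(\kappa_j)\hat\phi(\partial_xp_j)=-\phi^0+\mathcal H_T[K],$$
$$\sum_j\chi_T(\kappa_j)\hat\phi(\partial_tp_j)=\frac{\phi^1}2-\mathcal H_T\Big[\Big(u+\frac1{2z}\Big)K\Big].$$

Apply Lemma 3.2 in both half-planes and rescale $z\mapsto Tz$. The $L^1(0,\ell)$ norms of both error terms are at most
$$C\iint|\bar\partial\chi(z)|\;\big|(Tz)^2\phi(Tz)\big|\;\frac{\Lambda(Tz)}{T|\operatorname{Im}z|}\,d^2z .$$
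This expression does not depend on $t$. Its integrand is bounded, by Lemma 5.2(1) and the choice of $\chi$. For nonreal $z$, the integrand tends to $|\bar\partial\chi|\,|\alpha|\,\tau=0$. Dominated convergence finishes the proof. ∎

By Proposition 2.2 and (Q1), there is a solution in $\operatorname{Iso}(\Delta)$. Taking $(x,t)=(\ell,0)$ and using Lemma 4.2, we obtain
$$\sum_{j\in\mathcal J}|j|\oint_{\mathcal T_j}\hat\phi=-\ell\,\phi^0\qquad(\phi\in\mathcal V).\tag{6.1}$$

## 7. The Abel map

**Lemma 7.1.** An element of $\mathcal V$ is determined by its periods.

*Proof.* If all periods vanish, then $\phi^0=0$ by (6.1). So $h$ extends harmonically to all of $\Omega$. It vanishes on $E$ and at infinity, so $h=0$ and $\phi=0$. ∎

For $n\in\mathcal J$, Lemma 5.1 with $F=\{n\}$ gives $\phi_n=\phi_{n,\kappa^n}$ whose periods vanish for $j\ne n$. Since $\phi_n^0=1$, formula (6.1) shows that its $n$th period is $-\ell/|n|$. By Lemma 7.1, $\phi_n$ depends only on $\Delta$.

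With $o_j=(b_j,0)$, define
$$\theta_n(p)=-\frac{|n|}\ell\sum_{j\in\mathcal J}\int_{o_j}^{p_j}\hat\phi_n\pmod 1,\tag{7.1}$$
$$v_n=\frac{\phi_n^1}2=\frac14\Big(\frac1{a_n}+\frac1{b_n}\Big)+\frac14\sum_{j\in\mathcal I\setminus\{n\}}\Big(\frac1{a_j}+\frac1{b_j}-\frac2{\kappa_j^n}\Big).\tag{7.2}$$
By (5.1), the series (7.1) converges uniformly. So $\theta_n$ is continuous on $\mathcal T$.

**Proposition 7.2.** The map $\theta:\mathcal T\to(\mathbb R/\mathbb Z)^{\mathcal J}$ is a homeomorphism.

*Proof.* Since $\mathcal T$ is compact, it suffices to prove that $\theta$ is bijective.

*Surjectivity.* For a finite $F\subset\mathcal J$, freeze the coordinates outside $F$. Then $(\theta_n)_{n\in F}$ is a map of $|F|$-dimensional tori that induces the identity on first homology. It has degree one and is therefore onto. So the image of $\theta$ is dense. It is also compact.

*Injectivity.* Suppose $\theta(p)=\theta(p')$, and choose paths $\gamma_j$ in $\mathcal T_j$ from $p_j$ to $p_j'$. Adding a turn to $\gamma_i$ changes only the $i$th of the sums below. So we can arrange that
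$$\sum_j\int_{\gamma_j}\hat\phi_i=0\qquad\text{for every }i\in\mathcal J.\tag{7.3}$$
Take each $\gamma_j$ monotone within its homotopy class.

Suppose $p_n\ne p_n'$. Every $\phi_{n,\kappa}$ has a strict constant sign inside $\Gamma_n$. By compactness, there is $c>0$ such that
$$\Big|\int_{\gamma_n}\hat\phi_{n,\kappa}\Big|\ge c\qquad\text{for all }\kappa\text{ with }\kappa_n=c_n.\tag{7.4}$$

Let $N\ge|n|$ and $F=\{j\in\mathcal J:|j|\le N\}$. For $j\neq n$, if $\kappa_j$ is an endpoint of $\Gamma_j$, then $\phi_{n,\kappa}$ has constant sign inside $\Gamma_j$. The two endpoints give opposite signs, and the other coordinates of $\kappa$ do not affect this sign.

We can therefore choose endpoints $\kappa_j$, $j\in F\setminus\{n\}$, so that each $\int_{\gamma_j}\hat\phi_{n,\kappa}$ with $j\in F$ is zero or has the sign of $\int_{\gamma_n}\hat\phi_{n,\kappa}$. Complete $\kappa$ by Lemma 5.1, and put $\phi=\phi_{n,\kappa}$.

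The periods of $\phi$ vanish outside $F$. By Lemma 7.1, $\phi$ is a finite linear combination of the $\phi_i$, $i\in F$. So (7.3) holds with $\phi$ in place of $\phi_i$. It follows that
$$c\le\Big|\sum_{j\in F}\int_{\gamma_j}\hat\phi\Big|=\Big|\sum_{j\notin F}\int_{\gamma_j}\hat\phi\Big|\le2\sum_{|j|>N}\int_{\Gamma_j}|\phi|\,d\xi .$$
The last inequality holds however often $\gamma_j$ winds, because those periods are zero. By (5.1), the right side tends to zero as $N\to\infty$. This is a contradiction. ∎

**Proof of Theorem A.** Part (1) was proved in Section 2. Part (2) follows by composing the homeomorphisms of Lemma 3.1 and Proposition 7.2. Part (3) follows from Proposition 4.1 and from Proposition 6.1 applied to $\phi_n$. ∎

**Proof of Corollary B.** By Theorem A, a solution is the image under $\theta^{-1}$ of a linear orbit on a compact torus. This gives uniqueness and almost periodicity in $\mathcal D$. The statement in $H^s$ follows by interpolation with the uniform $H^1$ bound.

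Let $\upsilon_0=0$. If $X(t_k)\to X(0)$ in $\mathcal D$, then $u(t_k)\rightharpoonup u_0$ in $H^1$, and
$$\|u(t_k)\|_{H^1}^2\le\mu(\mathbb T)=\|u_0\|_{H^1}^2.$$
So the convergence is strong.

By (2.3), $\tau=0$, and hence $\upsilon$ is singular for every element of $\operatorname{Iso}(\Delta)$. By (Q1) and uniqueness, every solution in $\operatorname{Iso}(\Delta)$ then satisfies
$$\upsilon(t)=0\quad\text{for almost every }t.\tag{7.5}$$
The map from initial data in $\operatorname{Iso}(\Delta)$ to $u\in L^2(0,1;H^1)$ is weakly continuous. By (7.5), the squared norm of $u$ equals $\mu(\mathbb T)$, which is continuous. So the map is continuous, and uniformly so by compactness.

Both inequalities in the corollary therefore hold whenever $(|n|v_nT/\ell)_n$ is close enough to $0$ in the torus. The set of such $T$ is relatively dense. ∎

## 8. Proof of Theorem C

**Step 1: there are bands on both sides of $0$.** Give $H^1(\mathbb T)$ the inner product $\int(f'g'+\frac14fg)$. The form $\langle m_0,fg\rangle$ defines a compact self-adjoint operator on this space.

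Taking $f=g=\sqrt\varphi$ with smooth $\varphi>0$ shows that the form takes both signs. So the operator has eigenvalues of both signs. At their reciprocals, (1.2) has a periodic solution, and hence $\Delta=1$. Thus $E_1$ and $E_{-1}$ both exist.

Let $B_0$ be the maximum of $|B(e_1)|$ and $|B(e_{-1})|$ over $\operatorname{Iso}(\Delta)$. Put
$$c_0=\frac{\mu(\mathbb T)}{2(e^\ell-1)},\qquad T_1=\frac\pi{\sqrt{2c_0}},\qquad T_0=2T_1+2\pi B_0 .$$
Suppose that $u_x$ is bounded near the graph of a characteristic over an interval $I$ of length $T_0$.

**Step 2: a bounded solution of a Riccati equation.** By (7.5) and continuity, $\mu(t)$ has bounded density near this graph for every $t$. There, $u$ is Lipschitz, while $P_x$ and $q$ are continuous and Lipschitz in $x$.

The nearby characteristics $y(t,\eta)$ form a bi-Lipschitz flow with $y_{tt}=-P_x(y,t)$. Differentiating in $\eta$ gives, almost everywhere,
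$$y_{\eta t}=u_xy_\eta,\qquad y_{\eta tt}=\big(u^2+\tfrac12u_x^2-P\big)y_\eta .$$
Fix a label $\eta$ for which these equations hold, and put $\gamma=y_{\eta t}/y_\eta$. Along this characteristic $\gamma$ is bounded on $I$, and
$$u'=-P_x,\qquad \gamma'=-\tfrac12\gamma^2+u^2-P .$$

**Step 3: $u$ keeps one sign on this characteristic.** This step uses an argument of McKean [M] and Brandolese [Br]. Put $\tilde q=P+P_x-\frac12u^2$. Both $q+q_x$ and $\tilde q-\tilde q_x$ are nonnegative measures of mass $\mu(\mathbb T)/2$. Hence $q,\tilde q\ge c_0$.

The functions $k_1=-u-\gamma$ and $k_2=u-\gamma$ satisfy
$$k_1'=\tfrac12k_1k_2+\tilde q,\qquad k_2'=\tfrac12k_1k_2+q .$$
At a zero of $u$ we have $k_1=k_2$. If this value is nonnegative, then afterwards $k=\min(k_1,k_2)$ satisfies $k'\ge k^2/2+c_0$ and blows up within time $T_1$. If it is negative, the same happens backward in time.

So $u$ has no zero on the central subinterval $I'\subset I$ of length $2\pi B_0$.

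**Step 4: Sturm comparison.** Choose $z\in\{e_1,e_{-1}\}$ with $zu<0$ on $I'$. Near the characteristic, $w$ and $\beta$ are bounded. Hence $V^\varepsilon+uU^\varepsilon\to W$ and $M_\varepsilon\to M$ boundedly there. From (4.2) and $\partial_xM_\varepsilon=[U^\varepsilon,M_\varepsilon]$ we get
$$\frac d{dt}M(z;y(t),t)=[W,M].$$

Since $\Delta(z)=0$, the matrix $M$ has the eigenvalue $i$. So there is a nonzero solution $\Psi=(f,g)^T$ of $\Psi'=W\Psi$ with $M\Psi=i\Psi$ throughout $I'$. Then $f\ne0$ and $g/f=(i-A)/B$, and therefore
$$(\arg f)'=-\frac1{2B}.$$
The function $B$ does not vanish, because $A^2+BC=-1$. Hence $\arg f$ changes by at least $\pi$ on $I'$.

Eliminating $g$ gives
$$f''=\Big(\frac1{16z^2}-\frac u{4z}+\frac{u^2-P}2\Big)f .$$
This equation therefore has a nontrivial real solution with two zeros in $I'$. Since $\frac1{16z^2}-\frac u{4z}>0$, Sturm's theorem shows that every real solution of $f''=\frac12(u^2-P)f$ vanishes somewhere in $I'$. But $\exp(\frac12\int\gamma)$ is a positive solution. This contradiction proves Theorem C. ∎
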